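\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\bf A Brjuno--type threshold for Kasner chains\\ in the Mixmaster universe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An estimate without small divisors, obtained by variation of constants along a non--periodic motion, is applied to the vacuum Bianchi VIII and IX cosmologies. We prove that a heteroclinic chain of the Kasner map is followed, bounce by bounce, by some solution if and only if its continued fraction satisfies two explicit conditions, which are weaker than Brjuno's. When they hold, the chain is followed by a real--analytic hypersurface of solutions. In the weaker sense of shadowing, every infinite chain is attained by such a hypersurface.
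\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the way a homogeneous vacuum universe of Bianchi type VIII or IX approaches its singularity. According to Belinskii, Khalatnikov and Lifshitz \cite{BKL} and to Misner \cite{Mi}, the approach is an endless sequence of ``Kasner epochs''. During an epoch the logarithms of the three scale factors move linearly. The epoch ends with a bounce on a curvature wall, and an explicit rule, the Kasner map, gives the next one. Iterating the rule produces a {\it chain}, encoded by the continued fraction of a single number.

A chain is an idealised object, and we ask which chains are followed by true solutions. The difficulty comes from three exceptional Kasner states, the Taub points, where the picture degenerates. A large partial quotient drives the chain close to one of them, and all the known constructions restrict the size of the partial quotients. We show that a restriction is necessary, and we determine it exactly.

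\medskip\noindent
In a left--invariant coframe the metric is $-e^{-(x_1+x_2+x_3)}d\tau^2+\sum e^{-x_i}\omega_i^2$. With $\{i,j,l\}=\{1,2,3\}$, the vacuum equations are
\begin{gather}
\dot x_i=v_i\,,\qquad \dot v_i=N_i^2-(N_j-N_l)^2\,,\qquad N_i=\pm e^{-x_i}\,,\label{ode}\\
v_1v_2+v_2v_3+v_3v_1=W:=\sum_iN_i^2-2\sum_{i<j}N_iN_j\,.\label{con}
\end{gather}
The signs of the $N_i$ are fixed once and for all. They agree in type IX and do not in type VIII. The difference of the two sides of (\ref{con}) is a first integral of (\ref{ode}). We orient time so that $\Theta:=v_1+v_2+v_3>0$. Solutions then exist for all $\tau\ge0$, and the singularity is at $\tau=+\infty$ \cite[\S1]{RT}. The normalised state
$$z:=(v,N)/\Theta$$is, up to a linear change, that of Wainwright and Hsu. It moves in a four--dimensional manifold $\mathcal M$.

The {\it Kasner circle} $\{N=0\}$ lies in the boundary of $\mathcal M$. Its points have $v/\Theta$ equal to a permutation of
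$$\frac{(-u,\ 1+u,\ u+u^2)}{1+u+u^2}\,,\qquad 1\le u\le\infty\,,$$
and the Taub points are those with $u=\infty$. From any other point there issues an explicit orbit along which only one $N_i$ is non--zero. It ends at a Kasner point with parameter $u-1$ if $u\ge2$, and $1/(u-1)$ if $u<2$. A point $p^0$ with irrational parameter $u_0$ thus generates an infinite {\it chain} of arcs $\Gamma_k$, $k\ge0$. The arc $\Gamma_k$ joins $p^k$ to $p^{k+1}$, and $p^k$ has parameter $u_k$. The number
$$\delta_k:=1/\max\{u_k,u_{k+1}\}$$
is comparable with the distance from $\Gamma_k$ to the Taub points.

\begin{definition}\label{def}
Given a solution and increasing times $\tau_k\to\infty$, $k\ge k_0$, put
$$\varepsilon_k:=|z(\tau_k)-p^k|+|z(\tau_{k+1})-p^{k+1}|+\max_{\tau_k\le\tau\le\tau_{k+1}}{\rm dist}\,(z(\tau),\Gamma_k)\,.$$
The solution {\it shadows} the chain if the times can be chosen so that $\varepsilon_k\to0$. It {\it follows} the chain if they can be chosen so that $\varepsilon_k/\delta_k\to0$.
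\end{definition}

The two notions agree for chains that keep away from the Taub points. Near those points the arcs are tiny, and only the second notion forces the solution to reproduce every bounce.

Ringstr\"om \cite{Ri} proved that generic type IX solutions approach the union of all the arcs, and Brehm \cite{Br} did the same for type VIII. These theorems do not say which chains occur, a question stressed in \cite{HU}. The first shadowed chains were found by B\'eguin \cite{Be} and by Liebscher, H\"arterich, Webster and Georgi \cite{LHWG}, for bounded partial quotients. They obtained hypersurfaces of solutions of class $C^1$ (under a non--resonance condition) and Lipschitz, respectively. Reiterer and Trubowitz \cite{RT} allowed polynomial growth of the partial quotients. B\'eguin and Dutilleul \cite{BD} obtained Lipschitz hypersurfaces under a ``moderate growth'' condition of power type, and proved that these fill a set of positive measure. See also \cite{SL} for Ho\v rava--Lifshitz gravity. In all the cases covered by \cite{Be,LHWG,RT,BD}, $u_0$ is Diophantine. To our knowledge, it was not known whether any condition is really needed.

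Write $u_0=[a_1;a_2,a_3,\dots]$ and let
$$Q_{-1}=0\,,\quad Q_0=1\,,\quad Q_n=a_nQ_{n-1}+Q_{n-2}\,,\qquad Q_n^*:=\min\{Q_{n-1},\,Q_n-Q_{n-1}\}\,.$$
Thus $Q_n^*=Q_{n-1}$ if $a_n\ge2$, and $Q_n^*=Q_{n-2}$ if $a_n=1$. By a {\it hypersurface} we mean a real--analytic embedded three--dimensional ball in $\mathcal M$ which is tangent to the flow. We prove the following, in both types.

\begin{theorem}[The threshold]\label{main}
For a chain with irrational parameter $u_0$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] Some solution follows the chain.
\item[\rm(ii)] There is a hypersurface all of whose points follow the chain.
\item[\rm(iii)] The two conditions
\begin{equation}\label{B}
{\rm(B_1)}\quad\sum_{n}\frac{\log Q_{n+1}}{Q_n^2}<\infty\,,\qquad\qquad{\rm(B_2)}\quad\sup_{n\ge2}\frac{\log Q_{n+1}}{Q_nQ_n^*}<\infty
\end{equation}
are satisfied.
\end{itemize}
\end{theorem}

\begin{theorem}\label{all}
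For every infinite chain there is a hypersurface all of whose points shadow the chain.
\end{theorem}

Two comments are in order. The first is about (\ref{B}). It holds for every Brjuno number, and also for numbers as Liouvillean as $a_{n+1}=\lceil e^{Q_n}\rceil$. It fails for $a_{n+1}=\lceil e^{Q_n^2}\rceil$, and on a residual set. Neither condition implies the other. If $a_{n+1}=\lceil \exp Q_n^{3/2}\rceil$, only $\rm(B_1)$ holds. If $a_n=2$ and $a_{n+1}=\lceil e^{Q_n^2}\rceil$ for all even $n$, only $\rm(B_2)$ holds. The form of Theorem \ref{main} recalls the theorem of Brjuno and Yoccoz \cite{Y}, and series like $\rm(B_1)$ are studied in \cite{LMPS}. Here, however, the conditions do not come from small divisors. Each bounce lowers a certain positive quantity, and $\rm(B_1)$ says that the total loss is finite. Condition $\rm(B_2)$ says that, when the chain turns towards a Taub point, the two inactive walls are weak enough to let it get that close.

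The second comment is about the method. To reach the true threshold one needs a normal form whose estimates contain no arithmetic at all. Ours is a variation of constants, in the spirit of Pinzari \cite{P}, who studies a three--body problem with a non--periodic unperturbed motion (see also \cite{FW}). She turns that motion into a linear drift, and solves the homological equation by a quadrature along the drift, in complex domains, so that no denominator appears. A bounce is a motion of the same kind. Variation of constants replaces the linearisation theorem of Takens used in \cite{Be}, and it yields analyticity, which seems to be new even for periodic chains. From \cite{RT} we borrow the coordinates adapted to a bounce and the idea of constructing solutions backwards from the singularity. The recursion of Section \ref{line} is a version of the approximate transfer map of \cite{RT}, which in turn refines \cite{BKL}.

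We leave three questions open.
\begin{itemize}
\item[$\rm Q_1)$] Is the set of {\it all} solutions following a given chain a countable union of hypersurfaces?
\item[$\rm Q_2)$] How regularly do the hypersurfaces depend on $u_0$?
\item[$\rm Q_3)$] What is the threshold for the chains of type $\rm VI_{-1/9}$ described in \cite{LU}?
\end{itemize}

In Section \ref{review} we review the bounces and their relation with continued fractions. In Section \ref{line} we study the broken line which approximates a solution. Section \ref{tools} contains the normal form. In Section \ref{suff} we prove a more precise version of (iii)$\Rightarrow$(ii), and deduce Theorem \ref{all}. In Section \ref{nec} we prove (i)$\Rightarrow$(iii). The implication (ii)$\Rightarrow$(i) is trivial.

\section{Review of the Kasner dynamics}\label{review}

Throughout, $|\cdot|$ is the maximum norm, and $c,C$ are positive constants which may change from line to line. They depend only on $u_0$, and in Section \ref{nec} also on the solution. We write $f\asymp g$ for $cg\le f\le Cg$.

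\subsection{Drift coordinates}

Put $\sigma_i:=x_j+x_l$ and $s_i:=v_j+v_l$, so that $|N_jN_l|=e^{-\sigma_i}$. Equations (\ref{ode}) give
\begin{equation}\label{s}
\dot\sigma_i=s_i\,,\qquad \dot s_i=2N_i(N_j+N_l-N_i)\,,
\end{equation}
and the constraint (\ref{con}) is equivalent to
\begin{equation}\label{con2}
s_js_l=v_i^2+W\,.
\end{equation}
Single out one axis, to be called {\it active}. Label it $0$, and label the other two $+$ and $-$. Define $\nu>0$ and $\xi$ by
\begin{equation}\label{chart}
v_0=\nu\tanh\xi\,,\qquad e^{-x_0}=\nu/\cosh\xi\,.
\end{equation}
With $D:=N_+-N_-$, one finds from (\ref{ode})
\begin{equation}\label{xi}
\dot\xi=\nu-D^2/\nu\,,\qquad \dot\nu=-D^2\tanh\xi\,.
\end{equation}
In the {\it drift coordinates} $X:=(\xi,\sigma_+,\sigma_-)$, $Y:=(\nu,s_+,s_-)$ the system therefore reads
\begin{equation}\label{drift}
\dot X=Y+F'(X,Y)\,,\qquad \dot Y=F''(X,Y)\,.
\end{equation}
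Since $|N_\pm|=e^{-\sigma_\mp}\cosh\xi/\nu$ and $|N_0N_\pm|=e^{-\sigma_\mp}$, the function $F=(F',F'')$ is holomorphic for $\nu\neq0$. Moreover, for $|\nu|\le2$ and $y\ge0$,
\begin{equation}\label{F}
|F|\le C|\nu|^{-3}e^{-y}\qquad{\rm if}\quad \Re\sigma_\pm-|\Re\xi|\ge y\,.
\end{equation}

\subsection{Chains and continued fractions}

The arcs correspond to $N_\pm=0$ and $F=0$. Along an arc, $\xi$ runs over the real line and
$$Y=(R\rho,\ R^2,\ \rho^2)\,,\qquad R>\rho>0\,,\qquad u=R/\rho\,.$$
The inequality $R>\rho$ fixes the labels $\pm$. With $r:=R-\rho$, the velocity $(v_0,v_+,v_-)$ goes from
$$\big(-R\rho,\ \rho(R+\rho),\ R(R+\rho)\big)\qquad{\rm to}\qquad(R\rho,\ -\rho r,\ Rr)\,.$$
At the final point $s_0=r^2$ and $s_-=\rho^2$. So the next active axis is $+$, and the next pair $(R,\rho)$ is $(r,\rho)$ arranged in decreasing order. This is Euclid's subtractive algorithm.

Denote by $i_k$ the active axis of $\Gamma_k$ and by $(R_k,\rho_k)$ its pair, starting from $(1,1/u_0)$. Let $\beta_0=1$, $\beta_1=1/u_0$ and $\beta_{n+1}=\beta_{n-1}-a_n\beta_n$. The $n$--th {\it era}, $n\ge1$, consists of the $a_n$ arcs with
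$$(R_k,\rho_k)=(\beta_{n-1}-h\beta_n,\ \beta_n)\,,\qquad 0\le h<a_n\,.$$

From now on we take $Q_{-1}=1$ instead of $0$. This multiplies each $Q_n$, $n\ge0$, by a factor in $[1,2]$, and does not affect (\ref{B}). Then $Q_n\beta_n+Q_{n-1}\beta_{n+1}=1+1/u_0$, whence $\beta_n\asymp1/Q_n$. To the arc in position $h$ of era $n$ we attach the {\it weights}
\begin{equation}\label{weights}
(\mathsf A_k,\mathsf B_k):=(Q_{n-1},\ hQ_{n-1}+Q_{n-2})\,.
\end{equation}
They obey the recursion $(\mathsf A,\mathsf B)\mapsto(\mathsf A,\mathsf A+\mathsf B)$, followed by an exchange of the two entries at the end of each era. On the last arc of era $n$ we have $R_k<2\beta_n$ and $\mathsf B_k=Q_n-Q_{n-1}$.

Finally, put $m_k:=Q_n$ if $\Gamma_{k+1}$ belongs to era $n$. The sequence $m_k\ge2$ is non--decreasing, and it takes the value $Q_n$ at most $a_n$ times. We have $\rho_{k+1}\asymp1/m_k$, $\delta_k\ge c/m_k$ and $k\le m_k$.

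\section{A closer look at the broken line}\label{line}

In this section and the next we assume (\ref{B}). A {\it line} is a pair $\ell=(\alpha,v)\in\C^6$, standing for the motion $x=\alpha+\tau v$.

When $F$ is dropped, (\ref{chart}) shows that $x_0$ has the asymptotes $\mp\xi-\log2\nu$ as $\tau\to\mp\infty$, while $\sigma_\pm$ are affine in $\tau$. So, if the active axis is $i$, the incoming asymptote $(\alpha,v)$ determines the outgoing one through
$$S_i(\alpha,v):=\Big(\alpha-2\big(\alpha_i+\log(-2v_i)\big)e^{(i)},\ v-2v_ie^{(i)}\Big)\,.$$
Here $e^{(i)}$ has $i$--th component $1$ and the other two equal to $-1$.

Let $v^0$ be the initial velocity of $\Gamma_0$, and let $K$ be a large number. Put
$$\mathcal A:=\{\alpha\in\C^3:|\alpha-(K,K,K)|<1\}\,,\qquad M_k:=Km_k\,.$$
For $\alpha\in\mathcal A$ define
$$w:=(\alpha,v^0)\,,\qquad\Phi_k:=S_{i_{k-1}}\circ\dots\circ S_{i_0}\,,\qquad\ell_k:=\Phi_k(w)\,.$$
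The lines $\ell_k$ and $\ell_{k+1}$ meet at the (complex) time $t_k$ at which the active coordinate equals $L_k:=-\log(2R_k\rho_k)$. We divide time at
$$\tau_0:=0\,,\qquad\tau_{k+1}:=(t_k+t_{k+1})/2\,.$$
These times are affine functions of $\alpha$.

\begin{lemma}\label{depth}
For $K$ large, all $\alpha\in\mathcal A$ and all $k\ge0$, the three coordinates of $\ell_k$ at time $\tau_k$ have real part at least $cK\log m_k$. Moreover $|\tau_{k+1}|\le M_k^C$. The constants do not depend on $K$.
\end{lemma}

\begin{proof}
Use the labels of $\Gamma_k$. Unprimed quantities refer to $t_k$, primed ones to $t_{k+1}$. Put
\begin{equation}\label{AB}
A_k:=R_k\,\sigma_-(t_k)\,,\qquad B_k:=\rho_k\,\sigma_+(t_k)\,.
\end{equation}
On $\ell_{k+1}$ the coordinate $x_+$ goes from $\sigma_--L$ to $L'$ with slope $-r\rho$. Hence $t_{k+1}-t_k=(\sigma_--L-L')/(r\rho)$. Since $s_-=\rho^2$, $s_0=r^2$ and $\sigma_0=\sigma_++\sigma_--2L$, we obtain
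\begin{equation}\label{rec}
r\sigma_-'=A-\rho(L+L')\,,\qquad\rho\sigma_0'=A+B-2\rho L-r(L+L')\,.
\end{equation}
The left hand sides are $A_{k+1}$ and $B_{k+1}$, exchanged if an era ends. In terms of $\bar A:=A+\rho L$ and $\bar B:=B+RL$ the recursion is, up to the same exchange,
$$(\bar A,\bar B)\mapsto(\bar A,\ \bar A+\bar B)-2L\,(\rho,\ R+\rho)\,.$$
Its homogeneous part has non--negative coefficients and is solved by the weights (\ref{weights}).

The expressions $R\sigma_-+\rho x_0$ and $\rho\sigma_++Rx_0$ are constant along $\ell_0$. Evaluating them at $\tau=0$ gives $\bar A_0=(2R_0+\rho_0)K+O(1)$ and $\bar B_0=(R_0+2\rho_0)K+O(1)$.

In era $n$ we have $|L|\le C\log Q_n$. After $h\le a_n$ steps, the forcing terms of that era have contributed at most $C\beta_{n-1}\log Q_n$ to $\bar A$, and at most $h$ times as much to $\bar B$. This is at most $CQ_{n-1}^{-2}\log Q_n$ times the weights, and by positivity the same bound holds at all later steps. By $\rm(B_1)$, the contribution of all the forcing terms is at most $C$ times the weights.

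Furthermore $\rho|L|\le C$. By $\rm(B_2)$, $R|L|\le CQ_{n-1}^{-1}\log Q_n\le CQ_{n-2}\le C\mathsf B_k$. So, for $K$ large,
\begin{equation}\label{size}
\Re\sigma_-(t_k)\asymp K\mathsf A_k/R_k\,,\qquad\Re\sigma_+(t_k)\asymp K\mathsf B_k/\rho_k\,,
\end{equation}
and the same holds for the moduli. The bound on $\tau_{k+1}$ follows.

We claim that
\begin{equation}\label{two}
\Re\sigma_\pm(t_k)\ge cK\log m_k\,,\qquad\Re\sigma_-(t_k)\ge cK\log m_{k+1}\,.
\end{equation}
If $\Gamma_k$ lies in era $n$ and is not its last arc, then $m_k=Q_n$. The two quantities in (\ref{size}) are at least $cKQ_{n-1}^2$ and $cKQ_n$, which suffices by $\rm(B_1)$. If $\Gamma_k$ is the last arc, then $m_k=Q_{n+1}$. Both quantities are at least $cKQ_nQ_n^*$, which suffices by $\rm(B_2)$.

For the second inequality we may suppose $m_{k+1}\neq m_k$. Then $\Gamma_{k+1}$ is the last arc of some era $n$, and $m_{k+1}=Q_{n+1}$. If $a_n\ge2$, then $R_k<3\beta_n$ and $\Re\sigma_-(t_k)\ge cKQ_{n-1}Q_n$. If $a_n=1$, then $\Gamma_k$ ends era $n-1$ and $\Re\sigma_-(t_k)\ge cKQ_{n-2}Q_{n-1}\ge cKQ_{n-2}Q_n/2$. In both cases $\rm(B_2)$ applies, and (\ref{two}) is proved.

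At time $\tau_{k+1}$ each coordinate of $\ell_{k+1}$ is the mean of its values at $t_k$ and $t_{k+1}$. Up to $O(\log m_{k+1})$, the coordinates $x_+$, $x_0$, $x_-$ are therefore
$$\tfrac12\sigma_-\,,\qquad\tfrac12\sigma_-'\,,\qquad\tfrac12(\sigma_++\sigma_0')\,.$$
By (\ref{two}) for $k$ and $k+1$, their real parts are at least $cK\log m_{k+1}$. The case of $\tau_0$ is immediate.
\end{proof}

\begin{lemma}\label{Phi}
For $j\le k+1$, the map $\Phi_j$ is biholomorphic on $\C^3\times\{|v-v^0|<M_k^{-C}\}$. On the balls of radius $M_k^{-C}$ about $w$ and $\ell_j$, respectively, $\Phi_j$ and $\Phi_j^{-1}$ have derivatives bounded by $M_k^C$.
\end{lemma}

\begin{proof}
Let $G_j$ be the product of the first $j$ reflections $v\mapsto v-2v_ie^{(i)}$. Let $E_j$ be the unimodular integer matrix of the first $j$ steps of Euclid's algorithm. The inverse of $E_j$ has non--negative entries and sends $(R_j,\rho_j)$ to $(1,1/u_0)$, so $|E_j^{\pm1}|\le Cm_k$. A Kasner velocity is quadratic in $(R,\rho)$, and $G_j$ is the symmetric square of $E_j$, up to finitely many possible changes of basis. Hence $|G_j^{\pm1}|\le Cm_k^2$. Now
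$$\Phi_j(\alpha,v)=\Big(G_j\alpha-2\sum_{q<j}\log\big(-2(G_qv)_{i_q}\big)\,G_jG_{q+1}^{-1}e^{(i_q)},\ G_jv\Big)$$
is a shear followed by a linear map. The sum has at most $m_k+1$ terms, and $-(G_qv^0)_{i_q}=R_q\rho_q\ge cm_k^{-2}$. The lemma follows.
\end{proof}

\section{Set--up and analytic tools}\label{tools}

\subsection{A normal form along a non--periodic motion}

The perturbation $F$ in (\ref{drift}) is a finite sum of exponentials of $X$. If one tries to remove it by a series of exponentials, the homological equation $Y\cdot\partial_X\phi=f$ produces the divisors $\nu(j_0-j_+u-j_-/u)$, with integer $j_0,j_\pm$. These can be arbitrarily small, or zero. Since the drift is not periodic, we may instead solve the equation as in \cite[\S4]{P}, by the primitive
$$\phi(X+tY,Y)=\int_0^tf(X+t'Y,Y)\,dt'\,,$$
where $X$ ranges over a section. In \cite{P} this step is iterated finitely many times. We need only the following elementary estimate, obtained by variation of constants.

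\begin{proposition}\label{NF}
Let $T\in\C$ and $0<\varrho\le1$. Let $F$ be holomorphic, with $|F|\le\epsilon$, on the $\varrho$--neighbourhood of the segment $\{(X_*+tY_*,Y_*):t\in[0,T]\}$. Assume $4(1+|T|)^2\epsilon\le\varrho$. If
$$|(X,Y)-(X_*,Y_*)|<\frac{\varrho}{4(1+|T|)}\,,$$
then the solution of (\ref{drift}) with datum $(X,Y)$ exists for $t\in[0,T]$ and equals
$$(X+tY+\phi,\ Y+\psi)\,,\qquad{\rm with}\quad|\phi|,\,|\psi|\le(1+|T|)^2\epsilon\,.$$
The functions $\phi,\psi$ are holomorphic in $(X,Y,t)$. No condition on $Y_*$ is required.
\end{proposition}

\begin{proof}
The conjugacy equations between the free drift and (\ref{drift}) are solved by the quadratures
$$\psi(t)=\int_0^tF''\,dt'\,,\qquad\phi(t)=\int_0^t(\psi+F')\,dt'\,,$$
with $F$ evaluated at $(X+t'Y+\phi,Y+\psi)$. They give the stated bounds as long as this point stays in the neighbourhood. The free motion stays within $\varrho/4$ of the segment, so the point stays within $\varrho/2$, and it cannot leave. Holomorphy is that of the flow of a holomorphic vector field.
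\end{proof}

\subsection{The transfer maps}

The {\it tangent line} at time $\tau$ of a solution of (\ref{ode}) is $(x(\tau)-\tau v(\tau),v(\tau))$. For real $\alpha$, let $\mathcal F_k$ be the map which takes the tangent line at time $\tau_{k+1}$ to the tangent line at time $\tau_k$. We do not impose (\ref{con}) yet. Put $Y_k:=(R_k\rho_k,R_k^2,\rho_k^2)$.

\begin{proposition}\label{transfer}
There is $C_0$ such that the following holds for $K$ large and all $k\ge0$. The map $\mathcal F_k$ extends holomorphically in $(\alpha,\ell)$ to $\alpha\in\mathcal A$, $|\ell-\ell_{k+1}|<M_k^{-C_0}$, and there
$$|\mathcal F_k(\ell)-S_{i_k}^{-1}(\ell)|\le M_k^{C_0}m_k^{-cK}\,.$$
For real $(\alpha,\ell)$, the corresponding solution satisfies
$$|Y-Y_k|+|N_+|+|N_-|\le M_k^{C_0}\big(|\ell-\ell_{k+1}|+m_k^{-cK}\big)$$
on $[\tau_k,\tau_{k+1}]$. The same bound holds for $|N_0|$ at the two ends, where $\xi$ has opposite signs.
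\end{proposition}

\begin{proof}
Consider the free drift $(X_k(\tau),Y_k)$ with asymptotes $\ell_k$ and $\ell_{k+1}$. At $\tau_k$ it has $\xi=L_k-x_0$ and $\sigma_\pm+\xi=x_\mp+L_k$, in terms of the coordinates of $\ell_k$. At $\tau_{k+1}$ it has $\xi=x_0-L_k$ and $\sigma_\pm-\xi=x_\mp+L_k$, in terms of those of $\ell_{k+1}$. By Lemma \ref{depth},
$$-\Re\xi(\tau_k)\,,\qquad\Re\xi(\tau_{k+1})\,,\qquad\Re\sigma_\pm-|\Re\xi|$$
are all at least $cK\log m_k$. For the last quantity this holds on the whole segment $[\tau_k,\tau_{k+1}]$, by concavity. By (\ref{F}), $|F|\le Cm_k^{6-cK}$ on the neighbourhood of radius $\varrho=R_k\rho_k/2\ge cm_k^{-2}$ of this segment of drift.

We write $\mathcal F_k$ as a composition of three maps.

The first passes from the state on $\ell$ at time $\tau_{k+1}$ to drift coordinates, by
$$\nu=(v_0^2+e^{-2x_0})^{1/2}\,,\qquad\xi=x_0+\log(v_0+\nu)\,.$$
Here $v_0$ is close to $R_k\rho_k$ and $|e^{-x_0}|\le Cm_k^{-cK}$. So these functions are holomorphic, and they differ from $v_0$ and $x_0+\log2v_0$ by at most $Cm_k^{C-cK}$.

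The second is the flow of (\ref{drift}) for the time $T=\tau_k-\tau_{k+1}$. Since $|T|\le M_k^C$, Proposition \ref{NF} applies for $K$ large. This flow differs from the free drift by at most $M_k^Cm_k^{-cK}$.

The third returns to the original variables at time $\tau_k$, by
$$x_0=-\xi-\log2\nu+\log(1+e^{2\xi})\,,\qquad v_0=\nu\tanh\xi\,,$$
and forms the tangent line. These functions are holomorphic, and they differ from $-\xi-\log2\nu$ and $-\nu$ by at most $Cm_k^{-cK}$.

If the three errors are dropped, the composition is exactly $S_{i_k}^{-1}$. Each of the error--free maps has derivative at most $M_k^C$. All the assertions follow.
\end{proof}

\section{Proof of Theorem \ref{main}: sufficiency}\label{suff}

We prove the following more precise statement.

\begin{theorem}\label{main1}
Assume (\ref{B}) and let $P\ge1$. For $K$ large there is a holomorphic map $\zeta:\mathcal A\to\C^6$, real for real $\alpha$, with
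$$|\zeta(\alpha)-(\alpha,v^0)|\le1/K\,,$$
which has the following property. For real $\alpha$, the solution of (\ref{ode}) with $(x,v)(0)=\zeta(\alpha)$ satisfies (\ref{con}), and $\varepsilon_k\le m_k^{-P}$ for all $k\ge0$.
\end{theorem}

\begin{proof}
Fix $P_1$ large with respect to $P$ and to the exponents in Lemma \ref{Phi} and Proposition \ref{transfer}. The maps
$$Z_k:=\Phi_k^{-1}\circ\mathcal F_k\circ\Phi_{k+1}$$
are holomorphic for $\alpha\in\mathcal A$ and $|\zeta-w|<M_k^{-P_1}$. There, for $K$ large,
$$|Z_k(\zeta)-\zeta|\le M_k^Cm_k^{-cK}\le M_k^{-P_1-3}\,,$$
because $m_k\ge2$. Also $\sum_jM_j^{-3}\le K^{-3}\sum_nQ_n^{-2}\le\frac12$. By downward induction on $k$, the points
$$\zeta_k^{(j)}(\alpha):=Z_k\circ\dots\circ Z_{j-1}(w)\,,\qquad k<j\,,$$
are well defined and holomorphic in $\alpha$, and they lie within $\frac12M_k^{-P_1}$ of $w$. By Montel's theorem and a diagonal argument, there is a subsequence $j\to\infty$ along which they converge for every $k$. The limits $\zeta_k(\alpha)$ are holomorphic, real for real $\alpha$, and
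$$\zeta_k=Z_k(\zeta_{k+1})\,,\qquad|\zeta_k-w|\le\tfrac12M_k^{-P_1}\,.$$
Put $\zeta:=\zeta_0$.

Let $\alpha$ be real. Then $\tau_{k+1}-\tau_k\ge1$, because $\xi$ grows by a large amount at speed $R_k\rho_k\le1$. The solution with datum $\zeta(\alpha)$ has tangent line $\Phi_k(\zeta_k)$ at time $\tau_k$, for every $k$. By Proposition \ref{transfer}, on $[\tau_k,\tau_{k+1}]$ the pair $(v,N)$ is within $M_k^{C-P_1}$ of the point of the unnormalised arc with the same $\xi$. At the two ends it is within the same distance of the ends of that arc. On the arc $\Theta\asymp R_k^2\ge cm_k^{-2}$, so $\varepsilon_k\le m_k^{-P}$ and $\Theta>0$. Finally, the difference of the two sides of (\ref{con}) is constant and tends to zero. So it vanishes.
\end{proof}

\begin{proof}[Proof of \rm(iii)$\Rightarrow$(ii)]
Take $P=2$. Since $\delta_k\ge c/m_k$, all the solutions of Theorem \ref{main1} follow the chain.

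Let $\alpha$ range over the real ball of radius $1/2$ concentric with $\mathcal A$. At $\tau=0$ we have $-\log|N_i/\Theta|=x_i+\log\Theta$. By Cauchy's estimates, these three functions of $\alpha$ are $C^1$--close to a translation. So $\alpha\mapsto z(0)$ is a real--analytic embedding into $\mathcal M$.

To see that its image is tangent to the flow, note that $\zeta_0^{(j)}(\alpha)$ is the state at time $0$ of the solution tangent to $\ell_j$ at time $\tau_j$. Replacing $\alpha$ by $\alpha+tv^0$ translates this solution in time by $t$. Hence $\zeta(\alpha+tv^0)$ is the image of $\zeta(\alpha)$ under the time--$t$ flow, for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
We shorten the long eras. Put $a_n'=a_n$ if $a_n\le n+1$. Otherwise let $a_n'\in\{n,n+1\}$ have the parity of $a_n$. The new continued fraction satisfies (\ref{B}). Start its chain with the same labelling of the axes, and take a hypersurface which follows it.

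Within an era, each step exchanges the labels $0$ and $+$. So, by the choice of parities, the last $a_n'$ arcs of era $n$ carry the same labels in the two chains. Their parameters differ by $O(1/n)$. Indeed, if $q$ is the first modified index after $n$, both tails $[0;a_q,\dots]$ and $[0;a_q',\dots]$ are at most $1/q$, and the maps $t\mapsto1/(a+t)$ do not increase distances. Hence corresponding arcs are $O(1/n)$--close.

The first $a_n-a_n'$ arcs of the original era, if there are any, have $u\ge n$. They lie within $O(1/n)$ of one Taub point, as does the initial point of the shortened era. We assign to them very short time intervals at the beginning of that era, which Definition \ref{def} permits. With this choice of times, $\varepsilon_k\to0$ for the original chain.
\end{proof}

\section{Proof of Theorem \ref{main}: necessity}\label{nec}

Suppose that a solution follows the chain. We show that it obeys (\ref{rec}) as an inequality, and we deduce (\ref{B}) from the positivity of the $\sigma_i$. The errors of Definition \ref{def} are only $o(1)$ in relative terms and might accumulate. Lemma \ref{acc} below prevents this.

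In this section $k$ is large, $o(\cdot)$ refers to $k\to\infty$, and $\tau_k$ are the times of Definition \ref{def}. We use the labels of $\Gamma_k$, and write
$$u=u_k\,,\qquad\theta=u-1\,,\qquad\mu=\min\{1,\theta\}\,,$$
so that $\delta_k\asymp\mu/u$.

\subsection{One bounce}

On $\Gamma_k$ we have $s_+/\Theta\asymp1$, $\nu/\Theta\asymp1/u$ and $s_+=u\nu$. Hence, on $[\tau_k,\tau_{k+1}]$,
\begin{equation}\label{tube}
N_\pm=o(\mu\nu)\,,\qquad s_+=u\nu\,(1+o(\mu))\,,\qquad s_-=u^{-1}\nu\,(1+o(\mu))\,.
\end{equation}
The last relation uses (\ref{con2}). By (\ref{xi}), $\dot\xi=\nu(1+o(\mu^2))$ and $d\log\nu/d\xi=o(\mu^2)$. So $\xi$ increases from a large negative to a large positive value. Since $v_\pm=s_\mp-v_0$,
\begin{equation}\label{v}
v_+/\nu=u^{-1}-\tanh\xi+o(\mu)\,,\qquad v_-/\nu=u-\tanh\xi+o(\mu u)\ge c\theta\,.
\end{equation}

Thus $|N_-|/\nu$ decays exponentially in $\xi$, with rate at least $c\mu u$. Outside the interval of length $2$ centred at the root of $\tanh\xi=1/u$, the ratio $|N_+|/\nu$ first decays and then grows, with rate at least $c\mu$. Therefore
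$$\int_{\tau_k}^{\tau_{k+1}}|N_+|\,d\tau=o(1)\,,\qquad\int_{\tau_k}^{\tau_{k+1}}|N_-|\,d\tau=o(1/u)\,.$$
By (\ref{s}), $|\dot s_\pm|\le C\nu|N_\pm|$. So $s_+$ and $s_-$ vary by factors $1+o(1/u)$ and $1+o(1)$, and $\nu$ varies by a factor $1+o(1)$.

Consequently $\Theta=s_++s_--v_0$ drops by $(2+o(1))\nu\asymp\Theta/u$ across the interval. Every era contains an arc with $u<2$. Hence $\Theta\to0$, and all the $x_i$ tend to $+\infty$.

We also need $s_0>0$. By (\ref{con2}),
$$s_0s_-=v_+^2+(N_0-N_+-N_-)^2-4N_+N_-\,.$$
This is positive, because (\ref{v}) gives $|v_+|+|N_0|\ge c\mu\nu$, while $N_\pm=o(\mu\nu)$. So {\it all the $\sigma_i$ are eventually increasing}.

Let $t_k$ now denote the time at which $\xi=0$. Put $\nu_k:=\nu(t_k)$ and
$$\Lambda_k:=-\log\nu_k=x_0(t_k)\,,\qquad\eta_k:=\max_ie^{-\sigma_i(t_k)/2}\,,$$
$$e_k:=\Big(\Big|\frac{s_+}{u\nu}-1\Big|+\Big|\frac{us_-}{\nu}-1\Big|\Big)(t_k)\,.$$
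Then $\Lambda_k\to\infty$, $e_k\to0$, $\eta_k\le\nu_k$, and $\eta_k$ is decreasing.

\subsection{Between two bounces}

On $[t_k,t_{k+1}]$ we keep the labels of $\Gamma_k$, and abbreviate $\nu=\nu_k$, $\nu'=\nu_{k+1}$. Comparing $\Theta$ at $\tau_{k+1}$ gives $\nu'\asymp\mu\nu\asymp\nu\theta/u$.

After $\tau_{k+1}$ the active axis is $+$. Call $\xi'$ its drift variable. By (\ref{tube}) for $k+1$, on $[\tau_{k+1},t_{k+1}]$ we have $s_0\asymp\theta\nu'$ and $s_-\asymp\nu'/\theta$. Moreover $v_0=s_--v_+$, $v_-=s_0-v_+$ and $v_+=\nu'(1+o(1))\tanh\xi'$. Together with (\ref{v}), this gives, on all of $[t_k,t_{k+1}]$,
\begin{equation}\label{rates}
v_0\ge c\nu-g\,,\qquad v_-\ge cu\nu'-g\,,\qquad-v_+\ge c\nu'-g\,,\qquad\int_{t_k}^{t_{k+1}}g\,d\tau\le C\,.
\end{equation}
Here $g=C\nu e^{-2\xi}$ before $\tau_{k+1}$, and $g=C\nu'e^{2\xi'}$ after it.

So, up to a bounded factor and starting from any time of the interval, $|N_0|$ and $|N_-|$ decay forwards with rates $c\nu$ and $cu\nu'$, and $|N_+|$ decays backwards with rate $c\nu'$. Also
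$$|N_0(t_k)|=\nu\,,\qquad|N_-(t_k)|\le C\nu'\,,\qquad|N_+(t_{k+1})|=\nu'\,.$$
In particular $|\dot s_i|\le C\nu|N_i|$ for each $i$.

\begin{lemma}\label{acc}
$e_k\log(1/\eta_k)=o(\Lambda_k)$.
\end{lemma}

\begin{proof}
Choose $t^*\in(t_k,t_{k+1})$ with $|N_0|=|N_+|$. At this time all the $|N_i|$ are at most $C\eta_k$; for $N_-$ we use $|N_-(t_k)|\le\eta_k^2/\nu\le\eta_k$. Moreover $v_+(t^*)<0$. This follows from (\ref{tube}) and (\ref{v}) if $t^*\le\tau_{k+1}$, and from $\xi'<0$ otherwise. By (\ref{con2}), at time $t^*$,
$$s_+=s_0+s_--2v_+=(\sqrt{s_0}+\sqrt{s_-})^2+O(\eta_k)\,.$$
By (\ref{rates}), $s_+$ varies by $O(\eta_k/\nu')$ on $[t_k,t^*]$. The same is true of $s_0$ on $[t^*,t_{k+1}]$, and of $s_-$ on the whole interval.

Put $y_k:=(\sqrt{s_+},\sqrt{s_-})(t_k)$. We have shown that $y_{k+1}$ is obtained from $y_k$ by the unimodular matrix which takes $(R_k,\rho_k)$ to $(R_{k+1},\rho_{k+1})$, with an error $O(\sqrt{\eta_k/\nu_{k+1}})$. So the numbers $d_k:=|\det(y_k,(R_k,\rho_k))|$ satisfy
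\begin{equation}\label{det}
|d_{k+1}-d_k|\le CR_k\sqrt{\eta_k/\nu_{k+1}}\,,\qquad d_k\le CR_k\sqrt{\nu_{k+1}}\,.
\end{equation}
For the second bound, note that (\ref{tube}) gives $d_k\le R_k\,\mu\sqrt{s_-}$, and that $\mu^2s_-\le C\mu\nu_k\le C\nu_{k+1}$.

Fix $k$ and put $\eta=\eta_k$. If $\nu_k<\eta^{1/32}$, then $\log(1/\eta)<32\Lambda_k$, and the lemma follows from $e_k\to0$.

Otherwise, let $j^*\ge k$ be the first index with $\nu_{j^*+1}<\eta^{1/8}$. For $k\le j<j^*$ the error in passing from $y_j$ to $y_{j+1}$ is $O(\eta^{7/16})$. The second entry of $y_j$ is at least $c\nu_j\ge c\eta^{1/8}$, and the sum of the entries drops by this amount up to that error. Hence $j^*-k\le C\eta^{-1/8}$. Since $R_j\le R_k$, (\ref{det}) gives
$$d_k\le CR_k\big(\eta^{1/16}+\eta^{7/16-1/8}\big)\le CR_k\,\eta^{1/16}\,.$$
Therefore, at time $t_k$,
$$\big|u^{-1}\sqrt{s_+/s_-}-1\big|=\frac{d_k}{R_k\sqrt{s_-}}\le C\eta^{1/16}/\nu_k\le C\eta^{1/32}\,.$$
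Also $s_+s_-=\nu_k^2+O(\eta^2)$ by (\ref{con2}). Thus $e_k\le C\eta^{1/32}$, and $e_k\log(1/\eta)$ is bounded.
\end{proof}

\subsection{The recursion and the conclusion}

Let $T:=t_{k+1}-t_k$ and $t:=\tau-t_k$. All integrals below are over $[t_k,t_{k+1}]$, and primes refer to $t_{k+1}$. The decay estimates give
\begin{equation}\label{ints}
\int t\,|\dot s_0|\le C\,,\qquad\int t\,|\dot s_-|\le\frac{C\nu\nu'}{(u\nu')^2}\le\frac C\theta\,,\qquad\int t\,(N_0-N_-)^2+\int|N_+|\le C\,.
\end{equation}

We first bound $T$. The function $\nu_+:=(v_+^2+N_+^2)^{1/2}$ equals $\nu'$ at $t_{k+1}$, and $|\dot\nu_+|\le(N_0-N_-)^2$. By (\ref{rates}), $-v_+\ge\nu_+-|N_+|-2g$. Integrating and using (\ref{ints}),
$$\nu'T\le x_+(t_k)-x_+(t_{k+1})+C=\sigma_--\Lambda_k-\Lambda_{k+1}+C\,.$$
By (\ref{rates}) again, $|N_0|$ and $|N_-|$ are at most $Ce^{-c\nu'T}$ at $t_{k+1}$. So $\nu'T\le C\log(1/\eta_{k+1})$, and Lemma \ref{acc} gives $e_{k+1}\nu'T=o(\Lambda_{k+1})$.

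At $t_{k+1}$ we have $s_-=\theta^{-1}\nu'(1+O(e_{k+1}))$ and $s_0=\theta\nu'(1+O(e_{k+1}))$. With (\ref{ints}), this yields
$$\sigma_-'\le\sigma_-+\theta^{-1}\big(\sigma_--\Lambda_k-\tfrac12\Lambda_{k+1}\big)\,,$$
$$\sigma_0'\le\sigma_++\sigma_--2\Lambda_k+C+\theta\big(\sigma_--\Lambda_k-\tfrac12\Lambda_{k+1}\big)\,.$$
Define $A_k,B_k>0$ by (\ref{AB}), now with the true values of $\sigma_\pm(t_k)$. Since $\theta=r/\rho$, we obtain
\begin{equation}\label{ineq}
r\sigma_-'\le A_k-\tfrac12\rho\,\Lambda_{k+1}\,,\qquad\rho\sigma_0'\le A_k+B_k\,.
\end{equation}
As before, the left hand sides are $A_{k+1}$ and $B_{k+1}$, exchanged if an era ends.

\medskip\noindent
{\it Proof of $\rm(B_1)$.} Put $J_k:=R_kA_k+\rho_kB_k>0$. Multiply the inequalities (\ref{ineq}) by $r$ and $\rho$, and add them:
$$J_{k+1}\le J_k-\tfrac12R_{k+1}\rho_{k+1}\Lambda_{k+1}\,.$$
So $\sum R_k\rho_k\Lambda_k<\infty$. Since $\nu_k\le C\Theta/u_k$ and $\Theta\to0$, we have $\Lambda_k\ge\log u_k$ for large $k$. In era $n$, the arcs with $h<a_n/2$ have $R_k\ge\beta_{n-1}/2$ and $u_k\ge a_n/2$. They contribute at least $c\beta_{n-1}^2\log(a_n/2)$ to the sum. Hence $\sum Q_{n-1}^{-2}\log a_n<\infty$. As $Q_n\le2a_nQ_{n-1}$ and $\sum Q_n^{-2}\log Q_n<\infty$, this is $\rm(B_1)$.

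\medskip\noindent
{\it Proof of $\rm(B_2)$.} By (\ref{ineq}) and induction, $A_k\le C\mathsf A_k$ and $B_k\le C\mathsf B_k$. On the last arc of era $n$ this reads
$$\sigma_-(t_k)\le CQ_{n-1}Q_n\,,\qquad\sigma_+(t_k)\le C(Q_n-Q_{n-1})Q_n\,.$$
On that arc $\mu=1/u_{k+1}\le1/a_{n+1}$. So (\ref{tube}) gives $e^{-\sigma_\mp}=|N_0N_\pm|\le1/a_{n+1}$ at time $t_k$. Therefore $\log a_{n+1}\le CQ_nQ_n^*$. Since $\log Q_{n+1}\le\log a_{n+1}+\log2Q_n$, condition $\rm(B_2)$ follows. This completes the proof of Theorem \ref{main}. \hfill$\square$

\end{document}
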